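# Recognising Haken 3-manifolds is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether a triangulated closed orientable 3-manifold is Haken is NP-complete. It is NP-hard even for hyperbolic rational homology spheres. We also prove that recognising boundary slopes is NP-hard.

## 1. Introduction

A closed orientable 3-manifold is *Haken* if it is irreducible and contains a two-sided incompressible surface other than a sphere. The problem HAKEN takes a triangulation of a closed orientable 3-manifold and asks whether it is Haken.

**Previous results.** Jaco and Oertel [JO] proved in 1984 that HAKEN is decidable. Burton and Tillmann [BT] gave a practical algorithm, whose worst-case bound is doubly exponential. Lackenby proved that incompressibility of the boundary of a 3-manifold is in NP ∩ co-NP [La2], and extended this to boundary patterns [La3]. Haraway and Hoffman [HH] gave certificates for essential tori, and Baroni [Ba] proved that fibredness is in NP.

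NP-hardness is known for several problems that ask for a surface of specified genus: Seifert surfaces [AHT], non-orientable surfaces [BMW] and Heegaard surfaces [BDS]. To our knowledge, no hardness result was known for HAKEN, where the genus is unrestricted.

**Theorem A.** *HAKEN is NP-complete. It is NP-hard, under deterministic polynomial-time many-one reductions, even for hyperbolic rational homology spheres.*

In particular, being non-Haken has no polynomial-time verifiable certificates unless NP = co-NP.

**Theorem B.** *Given a triangulated 3-manifold Y with torus boundary and a slope on ∂Y, it is NP-hard to decide whether that slope is a boundary slope. This holds even when Y is hyperbolic and contains no closed essential surface.*

The main new content is hardness. Membership in NP follows quickly from [La2].

**The idea.** Mattman, Maybrun and Robinson [MMR] enumerate the Hatcher–Thurston surfaces [HT] of a two-bridge knot by local binary choices. One decides whether to make a substitution at each term $b_i$ of a continued fraction, never at two adjacent terms. Each substitution changes the boundary slope by $\pm 2b_i$. Thus boundary slopes are signed subset sums.

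For a two-bridge diagram the $b_i$ are given in unary, so this subset-sum problem is easy. We transplant the mechanism from a row of twist regions to the crossings of a line arrangement in $\mathbb{RP}^2$. Each line gives a cusp. Each crossing carries a binary choice $\varepsilon_{jk}=\varepsilon_{kj}=\pm1$. A surface with $x_j$ sheets at the $j$th cusp then has slopes $\rho_j$ satisfying

$$\rho_jx_j=\sum_{k\ne j}\varepsilon_{jk}x_k. \tag{★}$$

We choose Dehn fillings for which every essential surface yields a positive solution of (★), and for which solving (★) is NP-hard.

The building blocks are those of Agol [Ag2] and Costantino–Thurston [CT]. Section 5 is inspired by Agol's small links, and the quadratic estimates of Section 6 by Hatcher's isotropy theorem [Ha].

Constants in $O(\cdot)$ are absolute.

## 2. A partition problem with small denominators

The following problem is NP-complete [Go]. We are given three-element subsets $S_1,\dots,S_{3k}$ of $\mathbb Z/3k$, with each element in exactly three of them. We ask whether $k$ of the subsets form an exact cover. Assume $k\ge2$.

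We encode this using prime denominators, an idea taken from [Wo]. Let $p_e$, for $e\in\mathbb Z/3k$, be the first $3k$ primes greater than 3. Put $n=4k$ and

$$a_j=2+\sum_{e\in S_j}\Big(\frac1{p_e}-\frac1{p_{e+1}}\Big)\quad(j\le 3k),\qquad a_j=2\quad(3k<j\le n).$$

Then $1<a_j<3$ and $\sum a_j=2n$. The numerator and denominator of each $a_j$ are bounded by a polynomial in $n$. A *partition* is a vector $s\in\{\pm1\}^n$ with $\sum s_ja_j=0$.

**Lemma 1.** *A partition exists if and only if an exact cover exists.*

*Proof.* An exact cover together with the last $k$ indices has sum $n$, and so gives a partition.

Conversely, suppose a set of indices has sum $n$, and that its subsets cover $e$ exactly $c_e$ times. The coefficient of $1/p_e$ in the sum is $c_e-c_{e-1}\in[-3,3]$. It is divisible by $p_e$, so it vanishes. Thus all $c_e$ have a common value $c$. If $d$ of the last $k$ indices are used, then $ck+d=2k$, so $c$ is 1 or 2. The chosen subsets, or the unchosen ones, form an exact cover. ∎

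## 3. The manifolds

### Blocks

Let $Q=([-2,2]\times[-1,1])\cup([-1,1]\times[-2,2])$, with coordinates $(u,v)$. The *block* $B$ is $Q\times\mathbb R/2\pi\mathbb Z$, oriented by $(u,v,\theta)$, with two thin open tubes removed. The *first* tube surrounds $\{u=0,\theta=0\}$. The *second* surrounds $\{v=0,\theta=\pi\}$.

The boundary of $B$ consists of four *pants* over the ends of $Q$, two tube annuli, and four *face annuli*. Each pants has coordinates $(w,\theta')$, with $|w|\le1$ and the hole centred at the origin. Its boundary circles are *cuffs*, and the two arcs $\theta'=0$ are *short seams*. On each of the six annuli, the set $\theta\in\{0,\pi\}$ consists of two spanning arcs, which we call *flat*.

Take $n+1$ lines $\Lambda_0,\dots,\Lambda_n$ in general position in $\mathbb{RP}^2$, for example those with coefficients $(1,j,j^2)$. The complementary faces are discs with at most $n+1$ corners. Build a regular neighbourhood of the lines from one copy of $Q$ at each crossing, with axes along the two lines. At crossings on $\Lambda_0$, let $\Lambda_0$ be the first line, $u=0$.

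Glue the corresponding blocks along their pants by maps $(w,\theta')\mapsto(\pm w,\pm\theta')$. The first sign is dictated by $\mathbb{RP}^2$. The second is chosen so that the orientations of the blocks agree. Call the resulting oriented manifold $X$. Fix once and for all a triangulation of $B$ in which the pants, seams and flat arcs are subcomplexes and all possible gluings are simplicial.

The boundary of $X$ has a torus $T_j$ for each line and a torus $T_f$ for each face. On a boundary torus $T$, let $\gamma_T$ be the class of a cuff. Let $\lambda_T$ be the closed path that follows flat arcs twice around $T$. Orient $T$ as the boundary of a filling solid torus, and orient these classes so that $\gamma_T\cdot\lambda_T=2$. On $T_j$, this says that $\gamma_T$ is a right-handed meridian for the direction of $\lambda_T$.

*Filling $T$ with coefficient $\rho_T$* means killing the primitive class proportional to $\lambda_T-\rho_T\gamma_T$.

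### Fillings

Let $N=K_0n^2$, where $K_0$ is a sufficiently large absolute integer. Put
$$\Pi=\prod_e p_e,\qquad H=3n\cdot n!\,(4\Pi)^n.$$
Let $t=F_m/F_{m+1}$, where $F_{m+1}$ is the first Fibonacci number exceeding $H$. Set $\tau=t/N$ and $w_j=\tau a_j$. The coefficients on the line tori are

$$\rho_0=\sum_{j=1}^n w_j=2n\tau,\qquad \rho_j=\frac1{w_j}-1\quad(1\le j\le n).$$

For each face choose $\rho_f\in\{N,N+1\}$ so that $(\lambda_{T_f}-\rho_f\gamma_{T_f})/2$ is an integral class. This class meets the cuff once. All coefficients are positive, and all except $\rho_0$ are at least $N/4$.

Let $M$ be the result of all the fillings. Let $Y$ be the result of all except that of $T_0$. Let $X'$ be the result of the face fillings only.

**Lemma 2.** *$M$ and $Y$ are hyperbolic and can be triangulated in time polynomial in $n$.*

*Proof.* The levels $\theta=0,\pi$ cut $B$ into two truncated octahedra. Thus $B$ is the double of a regular ideal octahedron along four alternate faces, as in [Ag2, CT]. Its pants are totally geodesic, so $X$ is hyperbolic.

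The standard horoballs meet each octahedron in unit squares. Hence cuffs have length 2, while flat arcs have length 1 and are perpendicular to the cuffs. If $T$ consists of $d$ annuli, the filling slope has length at least $\sqrt{d^2+\rho_T^2}$. This exceeds 6, since $d=n\ge8$ for lines and $\rho_f\ge N$ for faces. Filling along slopes of length greater than 6 preserves hyperbolicity, by the 6-theorem [Ag1, La1] and geometrisation.

The triangulation of $X$ has $O(n^2)$ tetrahedra. On each boundary torus choose edge loops that meet once and represent $\gamma_T$ and $(\lambda_T+i\gamma_T)/2$, where $i\in\{0,1\}$. Attach a collar whose outer torus has two triangles and has these classes as edges. To triangulate the collar, cut it along the two vertical annuli over the loops and cone the remaining ball.

Now fill with a layered solid torus. Its size is linear in the sum of the partial quotients of $(\rho_T+i)/2$. For faces this sum is $O(N)$.

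For lines, $(\rho_T+i)/2$ has the form $z=(at^{\pm1}+b)/c$, where $a,b,c$ are integers of polynomial magnitude and $a,c>0$. The partial quotients of $t^{\pm1}$ are at most 2. Therefore $|t^{\pm1}-p/q|\ge1/(4q^2)$ whenever the difference is non-zero. It follows that $|z-p/q|\ge1/(4acq^2)$ for $p/q\neq z$. So the partial quotients of $z$ after the integer part are at most $4ac$. Their number and the integer part are also polynomially bounded. ∎

## 4. Actions on trees

Let $\pi_1X$ act by isometries on a real tree $\mathcal T$. Write $|g|$ for translation length and $\operatorname{Min}(g)$ for the axis or fixed subtree. We use three standard facts [CM].

1. $d(p,gp)=|g|+2d(p,\operatorname{Min}g)$.
2. If $\operatorname{Min}g$ and $\operatorname{Min}g'$ are disjoint and at distance $d$, then $|g^{-1}g'|=|g|+|g'|+2d$.
3. Finitely many pairwise intersecting subtrees have a common point.

Each peripheral group has a signed translation homomorphism $t_T$ with $|t_T(g)|=|g|$. Put
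$$x_j=|\gamma_{T_j}|,\qquad \ell_f=|\gamma_{T_f}|,\qquad \ell=\max_f\ell_f.$$

### The group of a block

Base $B$ on the level $\theta=-\pi/2$. Let $h,k,h',k'$ be the upward circle fibres over $(1,1)$, $(-1,1)$, $(1,-1)$, $(-1,-1)$ respectively. The meridians of the two tubes are

$$\mu=hk^{-1}=h'k'^{-1},\qquad \nu=h^{-1}h'=k^{-1}k'.$$

The meridian $\mu$ is right-handed for the direction $-\partial_v$, and $\nu$ is right-handed for $-\partial_u$.

**Lemma 3.** *If these six elements have translation length at most $L$, then some point is moved at most $2L$ by each of the generators $h,h',\mu$ of $\pi_1B$.*

*Proof.* We have $h^{-1}h'=\nu$, $\mu^{-1}h=k$ and $\mu^{-1}h'=k'$. By fact 2, the Min sets of the generators are pairwise within $L/2$. Apply fact 3 to their closed $L/4$-neighbourhoods, and then apply fact 1. ∎

### Centres and shifts

Call the line $\Lambda_j$ *long* if $x_j>0$ and $x_j\ge10\ell$. Suppose the first line of a block is long, and put $x=|\mu|$. Identify the axis of $\mu$ with $\mathbb R$ so that $\mu(s)=s+x$.

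Since $x>|h|+|k|$, the sets $\operatorname{Min}k$ and $\operatorname{Min}h$ are disjoint. Let $[q,p]$ be the bridge from the former to the latter. The path
$$kp,\ kq,\ q,\ p,\ hp,\ hq$$
does not backtrack, and $\mu$ carries $[kp,kq]$ to $[hp,hq]$. So the path lies on the axis.

The sets $\operatorname{Min}h$ and $\operatorname{Min}k$ meet the axis in $[p,hp]$ and $[kq,q]$. Let $c(h)$ and $c(k)$ be the midpoints of these intervals. Then

$$c(h)-c(k)=x/2,\qquad h(s)=2c(h)-s\ \text{ for } s\in[q,p]. \tag{1}$$

The same holds for $h',k'$. If the second line is long, it also holds on the axis of $\nu$ for the pairs $h^{-1},h'^{-1}$ and $k^{-1},k'^{-1}$.

These points have an intrinsic description. A short seam in the universal cover joins a lifted line torus to a lifted face torus. When the line is long, the *centre* of the seam is the midpoint of the intersection of the Min sets of the two cuff elements. Centres are equivariant.

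A lifted flat arc of $T_j$ joins two lifted short seams. Its *shift* is the signed distance from the first centre to the second. Here the arc is oriented by $\lambda_{T_j}$ and the axis by $\gamma_{T_j}$. By (1), the two flat arcs on a tube annulus have the same shift. For the first tube it is
$$\delta=c(h')-c(h)=c(k')-c(k).$$
With the normalisation $t_{T_j}(\gamma_{T_j})=x_j$, telescoping gives

$$t_{T_j}(\lambda_{T_j})=2\sum_{\text{crossings on }\Lambda_j}\text{shift}. \tag{2}$$

**Lemma 4.** *Suppose the first line of a block is long.*

(a) *If $|\delta|\le x/10$, then $\nu$ acts as $s\mapsto s-2\delta$ on an interval of the axis of $\mu$. This interval lies in $\operatorname{Min}\nu$, and its ends are within $O(\ell+|\delta|)$ of $c(k)$ and $c(h)$.*

(b) *In all cases $|\nu|=2|\delta|$.*

(c) *If both lines are long, then for each of $h,k,h',k'$ its centres on the axes of $\mu$ and $\nu$ are within $\ell$ of each other.*

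(d) *If both lines are long and $\ell=0$, the shifts of the first and second tubes are $\varepsilon|\nu|/2$ and $\varepsilon|\mu|/2$. Here $\varepsilon=1$ if $\mu$ and $\nu$ translate their common segment in opposite directions, and $\varepsilon=-1$ otherwise.*

*Proof.* (a) Let $J=[c(k)+\ell/2,\ c(h)-\ell/2]$. By (1), $h'(s)=h(s-2\delta)$ on $(J+\delta)\cap(J+2\delta)$. This interval has length $x/2-\ell-|\delta|>2|\delta|$, so it lies in $\operatorname{Min}\nu$.

(b) If $|\delta|\le\ell$, use (a). Otherwise $\operatorname{Min}h$ and $\operatorname{Min}h'$ meet the axis of $\mu$ in disjoint intervals. Their bridge therefore lies on that axis and has length $|\delta|-(|h|+|h'|)/2$. Apply fact 2.

(c) By (b), $|\delta|>\ell$. Both centres of $h$ are within $\ell/2$ of the end of the bridge just described. The other three cases are identical.

(d) By (c), the four centres lie on both axes. Put $\varepsilon=\operatorname{sign}\delta$. The element $\nu$ translates from $c(h')$ towards $c(h)$, that is, in the direction $-\varepsilon$. Travelling along the second tube in the direction $-\partial_u$ takes $c(h)$ to $c(k)$. This displacement is $-x/2$ in the direction of $\mu$, and hence $\varepsilon x/2$ in the direction of $\nu$. ∎

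Combining (2) and (d) gives the additive slope formula.

**Corollary 5.** *If $\ell=0$ and all $x_j>0$, then $t_{T_j}(\lambda_{T_j})=\sum_{k\ne j}\varepsilon_{jk}x_k$, where $\varepsilon_{jk}=\varepsilon_{kj}$ is the sign in Lemma 4(d).*

### A cancellation on pants

For hyperbolic $g$, let $\omega_g(p,q)$ be $|g|$ times the signed distance from the projection of $p$ to the projection of $q$ on the oriented axis of $g$. For elliptic $g$, put $\omega_g=0$. This function is equivariant and additive along sequences of points. It satisfies $\omega_{g^{-1}}=-\omega_g$ and $|\omega_g(p,q)|\le|g|\,d(p,q)$.

**Lemma 6.** *If $g_1g_2g_3=1$ and each $g_i$ moves both $p$ and $q$ by at most $R$, then $\sum_i\omega_{g_i}(p,q)=O(R^2)$.*

*Proof.* This is immediate if $d(p,q)\le10R$. Otherwise, fact 1 shows that $[p,q]$, with length $R/2$ removed from each end, lies in every $\operatorname{Min}g_i$. Each $g_i$ translates along it by a signed amount $\sigma_i$, and $\omega_{g_i}(p,q)=\sigma_i\,d(p,q)+O(R^2)$. Applying $g_1g_2g_3=1$ to the midpoint gives $\sum\sigma_i=0$. ∎

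## 5. Actions in which every cuff is elliptic

Simplicial actions are always assumed to be without inversions.

Each face filling meets the fibre once. So $X'$ is the complement of a link in a circle bundle over $\mathbb{RP}^2$, and the link projects to the line arrangement. Write $X'_Z$ for the part of $X'$ over a set $Z$.

**Lemma 7.** *Let $\Omega\subset\mathbb{RP}^2$ be a disc whose boundary is transverse to the lines and avoids the crossings. Then $\pi_1X'_{\partial\Omega}\to\pi_1X'_\Omega$ is onto.*

*Proof.* The lines meet $\Omega$ in embedded chords, any two of which cross at most once. We induct on the number of chords plus the number of crossings. If there are no chords, $X'_\Omega$ is a solid torus.

Otherwise we use a standard innermost argument. A *cap* is a subdisc cut off either by a chord, or by a path that follows a chord from $\partial\Omega$ to its first crossing and then follows the other chord to $\partial\Omega$. Take a cap that is minimal under inclusion. Its corner, if it has one, is convex, since otherwise turning the other way gives a smaller cap.

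No chord crosses the frontier of the cap twice. So if a chord met its interior, one end of that chord would lie in the cap. Follow the chord from that end to its first crossing, and turn in a direction that stays in the cap. If there is no crossing, take the whole chord. This produces a smaller cap. Hence the minimal cap is an empty triangle or an empty half-disc.

Push $\partial\Omega$ inwards across this cap, including its corner or its chord, to obtain a smaller disc $\Omega'$. In the triangle case the link is a braid over the collar between the two boundaries, so its complement there is a product. In the half-disc case the complement is a product with one additional arc removed, and that arc is parallel into the outer boundary. In both cases the group of the outer boundary surjects onto the group of the collar. Apply the inductive hypothesis to $\Omega'$. ∎

**Proposition 8.** *If $\pi_1X'$ acts on a simplicial tree and every cuff is elliptic, then there is a global fixed point.*

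*Proof.* By Lemma 3, each block group fixes a vertex. We define an equivariant map from the universal cover of $X'$ to the tree in three stages.

- Send each lifted block to a vertex fixed by its group.
- Thicken each pants to $P\times I$. Map each lift, through $I$, to the path between the two chosen vertices. The pants group fixes this path.
- Over a face disc, the boundary values form a loop in the subtree fixed by the fibre. Extend over the disc within that subtree, constantly along fibres and transversely to edge midpoints.

The preimage of the edge midpoints descends to $X'_\Gamma$, where $\Gamma$ is a union of disjoint circles in $\mathbb{RP}^2$. The circles are two-sided because there are no inversions. Hence each bounds a disc.

Let $Z$ be the complement of the interiors of the outermost discs. A lift of $X'_Z$ maps into the ball of radius $1/2$ about a vertex, so $\pi_1X'_Z$ fixes that vertex. By Lemma 7 and van Kampen's theorem, $\pi_1X'_Z$ surjects onto $\pi_1X'$. ∎

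## 6. A non-trivial action gives a partition

**Proposition 9.** *Suppose $\pi_1X'$ acts on a simplicial tree without a global fixed point, and the filling slope on every $T_j$ is elliptic. Then $\ell=0$, all $x_j>0$, and a partition exists.*

*Proof.* On every boundary torus of $X$ we have $t_T(\lambda_T)=\rho_Tt_T(\gamma_T)$. Therefore, for every point $p$,

$$\omega_{\gamma_T}(p,\lambda_Tp)=\rho_T|\gamma_T|^2. \tag{3}$$

Put $L'=\max(\ell,x_1,\dots,x_n)$ and $L=\max(x_0,L')$. By Proposition 8, $L>0$.

**Step 1: $x_0$ dominates.** For each block $B$, Lemma 3 gives an equivariant map $\phi_B$ from the lifts of its vertices to $\mathcal T$ that sends adjacent vertices to points at distance $O(L)$. To obtain it, send a lift of a fixed spanning tree to the point provided by the lemma.

Lift the edge path $\lambda_T$, and apply $\phi_B$ to its part in each block $B$. This gives a sequence of points from some $p$ to $\lambda_Tp$. Where the path crosses a pants at a vertex $z$, the sequence *jumps* from $\phi_B(z)$ to $\phi_{B'}(z)$. We evaluate (3) along this sequence. Each step within a block contributes $O(L^2)$.

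A pants $P$ between $B$ and $B'$ is crossed six times in all, twice on each cuff. Base its cuffs at a vertex $z_0$ and orient them as its boundary, so that $g_1g_2g_3=1$. Since $\gamma_T\cdot\lambda_T>0$ on every torus, the direction of crossing determines the orientation of $\gamma_T$ in the same way for all three cuffs. Reversing both leaves $\omega$ unchanged.

Thus, for a suitable orientation of $P$, each jump on the $i$th cuff contributes
$$\omega_{g_i}\big(\phi_B(z_0),\phi_{B'}(z_0)\big)+O(L^2).$$
Here we have used a deck transformation to bring $z$ within bounded distance of $z_0$ in the lifted pants. By Lemma 6, the six jumps total $O(L^2)$.

Summing over all tori gives $\sum_T\rho_T|\gamma_T|^2=O(n^2L^2)$. Hence $NL'^2=O(n^2L^2)$. For large $K_0$ this forces $L=x_0$ and $L'\le x_0/10$. Rescale the metric so that $x_0=1$.

**Step 2: every line is long.** The line $\Lambda_0$ is long. Let $\delta_j$ be its shift at the crossing with $\Lambda_j$, and put $\xi_j=2\delta_j$. Lemma 4(b) and (2) give

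$$|\xi_j|=x_j,\qquad \sum_{j\ge1}\xi_j=\rho_0=\sum_{j\ge1}w_j. \tag{4}$$

We repeat Step 1 without $T_0$, now with errors $O(L'^2)$. For blocks not on $\Lambda_0$, Lemma 3 applies with $L'$.

For a block on $\Lambda_0$, let $B^\pm$ be the union of the pants $u=\pm2$ and its two adjacent face annuli. The generators $h,h'$ of $\pi_1B^+$ move $c(h)$ by $O(L')$. The generators $k,k'$ of $\pi_1B^-$ move $c(k)$ by $O(L')$. Use these two points to define $\phi$ separately on $B^+$ and $B^-$.

Ordinary steps, and the six jumps at any pants not on $\Lambda_0$, contribute $O(L'^2)$ as before. Two kinds of term remain.

- *Face paths crossing a pants on $\Lambda_0$.* Both adjacent maps send the face end of a lifted short seam to within $O(L')$ of its centre. So each such jump contributes $O(L'^2)$.
- *The path $\lambda_{T_j}$ crossing between $B^+$ and $B^-$ along the second tube.* This happens twice. By Lemma 4(a), each passage contributes
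$$\omega_\nu(c(h),c(k))+O(L'^2)=(-2\delta_j)(-1/2)+O(L'^2)=\delta_j+O(L'^2).$$

Consequently
$$\sum_{j\ge1}\Big(\frac1{w_j}-1\Big)\xi_j^2+\sum_f\rho_f\ell_f^2=\sum_{j\ge1}\xi_j+O(n^2L'^2).$$
Absorb $\sum\xi_j^2$ into the error and use (4) to complete the square:

$$\sum_{j\ge1}\frac{(\xi_j-w_j)^2}{w_j}+\sum_f\rho_f\ell_f^2=O(n^2L'^2).$$

We have $1/w_j\ge N/3$ and $\rho_f\ge N$. For large $K_0$ it follows that $|\xi_j-w_j|\le L'/200$ and $\ell\le L'/200$. Since $\tau<w_j<3\tau$, we get $L'\le4\tau$. Therefore $\xi_j\ge\tau/2$ and $\ell\le\tau/50$. So every line is long and every $\delta_j$ is positive.

**Step 3: $\ell=0$.** Lift $\lambda_{T_f}$. Whenever it crosses a cuff, record the centre of a nearest short seam ending on that lifted cuff. These centres lie in $\operatorname{Min}\gamma_{T_f}$. Changing the seam by a bounded power of $\gamma_{T_f}$ moves its centre by $O(\ell)$.

By Lemma 4(c), consecutive recorded points are therefore within $O(\ell)$ of each other. Hence
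$$\rho_f\ell_f=|\lambda_{T_f}|=O(n\ell).$$
Choose $f$ with $\ell_f=\ell$. Since $\rho_f\ge K_0n^2$, we conclude that $\ell=0$.

**Step 4: arithmetic.** Corollary 5 now gives (★), with $\varepsilon_{0j}=1$ because $\delta_j>0$.

Let $E$ be the symmetric $n\times n$ matrix with entries $\varepsilon_{jk}$ off the diagonal and 1 on the diagonal. Let $D=\operatorname{diag}(a_j)$, and write $a$ and $x$ for the column vectors indexed by $1,\dots,n$. Then (★) reads
$$x=\tau a+\tau DEx,\qquad \mathbf 1^{\mathsf T}x=2n\tau.$$
The matrix $I-\tau DE$ is invertible, since $3n\tau<1$. So $\tau$ is a root of
$$P(z)=\mathbf 1^{\mathsf T}\operatorname{adj}(I-zDE)\,a-2n\det(I-zDE).$$

Expanding the determinants shows that $\Pi^nP$ has integer coefficients of absolute value at most $H$. The reduced denominator of $\tau$ is at least $F_{m+1}>H$. By the rational root theorem, $P$ is identically zero.

Thus $\mathbf 1^{\mathsf T}(I-zDE)^{-1}a$ is constant. Its coefficient of $z^2$ is
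$$a^{\mathsf T}EDEa=\sum_ja_j(Ea)_j^2.$$
Hence $Ea=0$, and any row of $E$ is a partition. ∎

## 7. A partition gives an incompressible surface

**Proposition 10.** *If a partition exists, then $M$ is Haken.*

*Proof.* Let $s$ be a partition. Put $x_0=1$, $x_j=w_j$, $\varepsilon_{0j}=1$ and $\varepsilon_{jk}=s_js_k$ for $j,k\ge1$. Equation (★) holds for $j=0$ by the definition of $\rho_0$. For $j\ge1$ both sides equal $1-w_j$. Scale all the $x_j$ to be positive integers.

**Step 1: a multivalued submersion.** Let $\beta$ be a small smooth even function. Require it to be positive on $(-3/2,3/2)$, zero elsewhere, and non-increasing on $[0,\infty)$. Round the four inner corners of $Q$ by adding small fillets.

On the block with first line $\Lambda_j$ and second line $\Lambda_k$, set

$$\Phi=x_j\arg\!\big(u+i\beta(u)\sin\tfrac\theta2\big)+\varepsilon_{jk}x_k\arg\!\big(v+i\beta(v)\cos\tfrac\theta2\big).$$

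This is well defined modulo the group $D_\infty$ of maps $y\mapsto\pm y+\pi m$, $m\in\mathbb Z$. Near a pants on $\Lambda_j$ it is equivalent to $x_j\arg(w+i\beta(w)\sin(\theta'/2))$. That expression is preserved by the gluings modulo $D_\infty$, so $\Phi$ is defined on all of $X$.

It has no critical points. Indeed, by symmetry suppose $|u|<3/2$. Then
$$\partial_u\Phi=\frac{x_j\sin(\theta/2)\,\big(u\beta'(u)-\beta(u)\big)}{u^2+\beta(u)^2\sin^2(\theta/2)}.$$
This vanishes only when $\sin(\theta/2)=0$. At such a point $u\neq0$ and $\partial_\theta\Phi=\pm x_j\beta(u)/(2u)\ne0$.

The monodromy of $\Phi$ is an action of $\pi_1X$ on $\mathbb R$. Face fibres act as reflections. In the block above, $\mu$ translates by $2\pi x_j$ and $\nu$ by $-2\pi\varepsilon_{jk}x_k$. By Corollary 5 and (★), the filling slope on every $T_j$ acts trivially.

Take the tubes thin enough that $\Phi$ has non-zero derivative around each meridian circle. Then $\Phi$ fibres each $T_j$ by curves of the filling slope. Extend it by meridian discs to a submersion on $M_1$, the manifold obtained from $X$ by filling only the line tori.

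**Step 2: behaviour on the face tori.** Near a face annulus, $\Phi\equiv\Phi_1+\Phi_2\pmod\pi$, where
$$\Phi_1=x_j\arctan\Big(\frac{\beta(u)}u\sin\frac\theta2\Big),\qquad \Phi_2=\varepsilon_{jk}x_k\arctan\Big(\frac{\beta(v)}v\cos\frac\theta2\Big).$$
At least one of $\beta(u),\beta(v)$ is positive. Take $\beta$ so small that $|\Phi_1+\Phi_2|<\pi/4$ on these annuli. Let $\Psi=\operatorname{dist}(\Phi,\pi\mathbb Z)$, which is a single-valued function on $M_1$.

Wherever $\Phi_1\Phi_2<0$, the two $\theta$-derivatives are non-zero and have the same sign. This has two consequences.

(i) *$\Psi$ vanishes on $T_f$ along a single curve, which meets each fibre once.* The zero of $\Phi_1+\Phi_2$ on each fibre is simple. Within a face annulus the curve stays in one of the halves $0\le\theta\le\pi$ and $\pi\le\theta\le2\pi$. So its intersection number with $\lambda_{T_f}$ is $O(n)$. Its intersection number with the filling slope is therefore at least $(N-O(n))/2\ge2$ in absolute value.

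(ii) *At each point of $T_f$ where $\Psi>0$, some vector pointing into $M_1$ increases $\Psi$.* If $\Phi_1\Phi_2<0$, perturb $\pm\partial_\theta$ inwards. Otherwise use $-u\partial_u-v\partial_v$, which strictly increases the absolute value of each non-zero $\Phi_i$.

**Step 3: the surface.** The set $\Sigma=\Psi^{-1}(0)$ is a properly embedded surface in $M_1$. For small $\kappa>0$, the set $U=\{\Psi\le\kappa\}$ is an $I$-bundle over $\Sigma$. It meets each $T_f$ in one vertical annulus $A_f$. By (i), $A_f$ winds at least twice around the filling solid torus $V_f$. Put
$$W_0=U\cup\bigcup_fV_f,\qquad W_1=\{\Psi\ge\kappa\},\qquad S=\partial W_0=\partial W_1.$$

By (ii) and a partition of unity, there is a vector field on $\{\kappa\le\Psi\le\pi/4\}$ that increases $\Psi$ and points inwards along $\partial M_1$. Its flow identifies this set with $S\times I$. The set $\{\Psi\ge\pi/4\}$ is an $I$-bundle over the closed surface $\Psi^{-1}(\pi/2)$. Hence $W_1$ is such a bundle too, and $S$ is $\pi_1$-injective in $W_1$.

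No component of $\Sigma$ is a disc. Otherwise its neighbourhood, together with some $V_f$, would be a punctured non-trivial lens space in the hyperbolic manifold $M$. So each $A_f$ is $\pi_1$-injective on both sides.

Suppose $S$ compresses in $W_0$. Choose a compressing disc that meets the annuli $A_f$ minimally. Innermost-circle and outermost-arc surgeries show that the intersection consists of spanning arcs of the annuli. It is non-empty, because the horizontal boundary of $U$ and the annuli $\partial V_f\setminus A_f$ are $\pi_1$-injective in their pieces.

An outermost subdisc then lies in $U$ or in some $V_f$, and its boundary crosses the annuli exactly once. In $U$ this is impossible, because the boundary of a disc meets $\Sigma$ an even number of times. In $V_f$ it is impossible because the winding number is at least two.

By the loop theorem, $S$ is $\pi_1$-injective on both sides, and hence in $M$. The component containing $\partial V_f\setminus A_f$ is not a sphere, since $\pi_1V_f$ injects into the group of its component of $W_0$. As $M$ is irreducible, it is Haken. ∎

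## 8. Proofs of the theorems

**Hardness in Theorem A.** If $M$ is Haken, then $\pi_1M$ acts without a global fixed point on the tree dual to an incompressible surface. Proposition 9 then gives a partition. Proposition 10 gives the converse. By Lemmas 1 and 2, this is a polynomial-time reduction from exact cover, and $M$ is always hyperbolic.

It remains to check that $b_1(M)=0$. Otherwise $\pi_1M$ acts non-trivially by translations on a simplicial line. Proposition 9 gives $\ell=0$, so the face fibres act trivially. Then so do the meridians $hk^{-1}$, contradicting $x_j>0$.

**Theorem B.** A closed essential surface in $Y$ would give an action without a global fixed point in which $\pi_1T_0$ is elliptic. This contradicts the conclusion $x_0>0$ of Proposition 9. So $Y$ has no such surface.

If the slope with coefficient $\rho_0$ is a boundary slope, it is elliptic on the dual tree, and Proposition 9 gives a partition. Conversely, if a partition exists, then $M$ is Haken. Isotope an incompressible surface to meet the solid torus that fills $T_0$ in as few meridian discs as possible. Its part in $Y$ is essential. That part cannot be closed, so it has the required boundary slope. ∎

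**Membership in NP.** We use three known results.

- A Haken manifold has a connected two-sided incompressible normal surface, other than a sphere, whose coordinates have polynomially many bits [JO, HLP].
- From a normal vector one can compute the topological type of the surface in polynomial time [AHT]. One can also compute the cut-open manifold as a handle structure of polynomial size together with $I$-bundles, given by their topological types and attaching annuli [La2, §9].
- Irreducibility of closed orientable 3-manifolds with $b_1>0$ is in NP [La2, Theorem 1.6].

The certificate begins with a normal vector $S$. The verifier checks that $S$ is connected, orientable and not a sphere. Let $W$ be the input manifold cut along $S$. The input is irreducible with $S$ incompressible exactly when every component of the double $DW$ is irreducible.

The bases of the $I$-bundles in $W$ may have exponentially large genus, so we first reduce it. Let $F$ be an orientable subsurface of a base, with positive genus and one boundary circle. The corresponding component of $DW$ has the form $Z\cup(F\times S^1)$. Its irreducibility does not depend on the genus of $F$, as the following cases show.

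- If $Z$ is reducible, so is the union. Indeed, $F\times S^1$ contains a non-separating torus and cannot lie in a ball.
- If $Z$ is irreducible with incompressible boundary, the union is irreducible.
- Otherwise $Z$ is a solid torus. The union is then reducible exactly when the meridian of $Z$ is the circle fibre.

The verifier therefore gathers all the handles of each base into such a subsurface and replaces it by one of genus one. The resulting manifold $W'$ can be triangulated in polynomial time. Each component of $DW'$ has $b_1>0$, because it retracts onto a component of $W'$, whose boundary has positive genus. The rest of the certificate certifies that these components are irreducible. This completes the proof of Theorem A. ∎
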